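# Every biplanar graph is 11-colorable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ringel's Earth–Moon problem (1959) asks for the largest chromatic number of a union of two planar graphs. The upper bound 12, which follows from Euler's formula, has not been improved since the problem was posed. We prove that 11 colors suffice, even for list coloring. The proof uses no computation.

## 1. Introduction

A graph is *biplanar* if it is the union of two planar graphs on the same vertex set. Ringel [12] asked how many colors such graphs need. A biplanar graph on $n\ge3$ vertices has at most $6n-12$ edges, so 12 colors suffice. Sulanke found a biplanar graph with chromatic number 9 (see [7]).

These have remained the best bounds, and Gethner [8] conjectures that the answer is 11. Szeider [13] recently proved by computer that biplanar graphs with independence number two are 9-colorable. He records as open the question whether 11 colors suffice in general [1, Problem 2]. We answer it.

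A graph is *$k$-choosable* if it has a proper coloring from every assignment of lists of size $k$.

**Theorem 1.** *Every biplanar graph is 11-choosable, and in particular 11-colorable.*

This proves the upper bound in Gethner's conjecture and leaves 9, 10 and 11 as the possible answers to Ringel's problem. It also gives an independent set of size at least $n/11$ in every biplanar graph on $n$ vertices. Král' had asked whether the ratio $1/12$ can be improved ([1, Problem 4]; see [13]).

Since $K_9$ is not biplanar [2, 14], Theorem 1 is a special case of the following result. Here $e(S)$ is the number of edges with both ends in $S$.

**Theorem 2.** *Let $G$ be a $K_9$-free graph with $e(S)\le 6|S|-9$ for every set $S$ of at least two vertices. Then $G$ is 11-choosable.*

Known density bounds for critical graphs do not reach this.

- Kostochka and Yancey [10] show that a 12-critical graph has at least $(65n-54)/11$ edges. This is sharp when large cliques are allowed.
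- For list coloring, the corresponding bound of Bradshaw, Choi, Kostochka and Xu [5] is average degree $11+1/9$ (see also [4]).
- Kelly and Postle [9] obtain stronger bounds for $k$-critical graphs, but only for large $k$ and clique number at most $k-\log^{10}k$.

**Method.** We use the potential method of [10] with variable list sizes, as in [4, 5, 9]. Our basic move comes from Lovász's proof of Brooks' theorem [11]: give two nonadjacent neighbors $x,y$ of a vertex $v$ the same color, so that $v$ can be colored last. We choose a potential for which this move pays for itself, provided the obstruction that remains has many edges to the rest of the graph. When it has few, we precolor a third neighbor of $v$. The resulting gain is large enough because the induction also determines all cases of small potential.

The only further result we use is the following.

**Degree-choosability theorem** (Borodin [3]; Erdős, Rubin and Taylor [6]). *If a connected graph is not colorable from some lists with $|L(v)|\ge d(v)$ for all $v$, then each of its blocks is a clique or an odd cycle.*

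## 2. The inductive statement

Graphs are finite, simple and nonempty, and $V$ denotes the vertex set of $G$. We write $d_S(v)$ for the number of neighbors of $v$ in $S$, and $e(S,T)$ for the number of edges between disjoint sets $S$ and $T$.

A *pair* $(G,h)$ is a graph with an *excess function* $h:V\to\mathbb Z_{\ge0}$. A vertex is *low* if $h(v)=0$ and *high* otherwise. Put
$$h(S)=\sum_{v\in S}h(v),\qquad f_S(v)=d_S(v)-h(v),\qquad f(v)=d(v)-h(v).$$
A nonempty set $S$ is *reducible* if $G[S]$ is $L$-colorable whenever $|L(v)|\ge f_S(v)$ for all $v\in S$. Empty lists are allowed, so $S$ is not reducible if $f_S(v)\le0$ for some $v\in S$.

A pair is *admissible* if:

- **(A1)** $G$ is $K_9$-free, and $e(S)\le6|S|-9$ whenever $|S|\ge2$;
- **(A2)** $f(v)\le11$ for every $v$;
- **(A3)** no set is reducible.

Admissibility is preserved by increasing $h$, and by passing to an induced subgraph with the same $h$.

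The *potential* of a set $S$ is
$$Q(S)=4|S|+2h(S)-e(S),$$
and the potential of the pair is $Q(V)$. For disjoint sets, $Q(S\cup T)=Q(S)+Q(T)-e(S,T)$.

An *atom* is a clique of size 1 or 8, so an atom $A$ has $Q(A)=4+2h(A)$. The following pairs are *exceptional*.

| Type | Graph | Condition | Potential |
|---|---|---|---|
| E1 | an atom | $h(V)=0,1,2$ | $4,6,8$ |
| E2 | $K_7$ | $h(V)=0$ | $7$ |
| E3 | two disjoint atoms with $j$ edges between them | $(h(V),j)=(0,0),(0,1),(1,2)$ | $8,7,8$ |

The one or two cliques in this description are the *parts* of the pair. For types E1 and E2 we put $j=0$.

Two disjoint atoms with $j$ edges between them have potential $8+2h(V)-j$. Hence:

**(T)** *If $V$ is the disjoint union of two atoms with $j\le h(V)+1$ edges between them, and $Q(V)\le8$, then the pair is exceptional.*

**Theorem 3.** *Every admissible pair is exceptional or has potential at least 9.*

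The link with coloring is the following observation.

**Lemma 4.** *Suppose $G$ is not $L$-colorable, but all its proper induced subgraphs are. Then $h(v)=d(v)-|L(v)|$ is nonnegative, and $(G,h)$ satisfies (A3).*

*Proof.* If $|L(v)|>d(v)$, a coloring of $G-v$ extends to $v$. If $S$ is reducible, color $G-S$. Each $v\in S$ retains at least $f_S(v)$ colors, so the coloring extends to $S$. ∎

*Proof of Theorem 2 from Theorem 3.* Suppose $G$ is not colorable from some lists of size 11. Take a minimal non-colorable induced subgraph, with $n\ge 2$ vertices and $e$ edges. By Lemma 4 it is admissible with $h=d-11$. Its potential is
$$4n+2(2e-11n)-e=3(e-6n)<0.$$
By Theorem 3, every admissible pair has potential at least 4, a contradiction. ∎

The rest of the paper proves Theorem 3.

## 3. Three lemmas

In this section $(G,h)$ is admissible.

**Lemma 5.**

(a) *If $x,y$ are distinct nonadjacent vertices and $K$ is a clique of low vertices adjacent to both, then $|K|\le h(x)+h(y)+1$.*

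(b) *Let $K$ be a clique and $x\notin K$. If $K$ is an atom, or if $x$ has a non-neighbor in $K$, then $d_K(x)\le h(x)+h(K)+1$.*

*Proof.* (a) Suppose $k=|K|\ge h(x)+h(y)+2$. We show that $K\cup\{x,y\}$ is reducible. We may assume that the lists have size exactly $k+1$ on $K$, size $k-h(x)$ at $x$, and size $k-h(y)$ at $y$.

Fix $v\in K$. Since $|L(x)|+|L(y)|>|L(v)|$, either $x$ and $y$ have a common color, or one of them has a color outside $L(v)$. So we can color $x$ and $y$ using at most one color of $L(v)$. Now color $K$ greedily, with $v$ last.

(b) This is trivial if $|K|=1$. If $|K|=8$, then $x$ has a non-neighbor in $K$ by (A1). So let $y\in K$ be a non-neighbor of $x$. By (a), $x$ has at most $h(x)+h(y)+1$ low neighbors in $K$. It has at most $h(K)-h(y)$ high neighbors in $K$. ∎

**Lemma 6 (splitting).** *Let $V=A_1\cup A_2$, where $A_1\cap A_2=\{z\}$ and no edge joins $A_1-z$ to $A_2-z$. Suppose $h(z)\le d(z)$. Then $h(z)=t_1+t_2$ for nonnegative integers $t_i$ such that each $G[A_i]$ is admissible when $h(z)$ is replaced by $t_i$. The potentials of these two pairs sum to $Q(V)+4$.*

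*Proof.* Put $d_i=d_{A_i}(z)$. Let $s_i$ be the least nonnegative value at $z$ for which $G[A_i]$ has no reducible set. Sets avoiding $z$ are never reducible, and $s_i\le\min(h(z),d_i)$.

Suppose $s_1+s_2>h(z)$. Then both $s_i$ are positive, so there are sets $S_i\subseteq A_i$ containing $z$ that are reducible for the value $s_i-1$. Let $S=S_1\cup S_2$, and take lists on $S$ with $|L|\ge f_S$.

At most $d_{S_i}(z)-s_i$ colors of $L(z)$ fail to extend to a coloring of $S_i$. Otherwise the failing colors, taken as the list of $z$, would contradict the choice of $S_i$. Since $|L(z)|>d_S(z)-s_1-s_2$, some color extends to both sets. Thus $S$ is reducible, a contradiction.

So $s_1+s_2\le h(z)\le d_1+d_2$, and we can choose $t_i\in[s_i,d_i]$ with sum $h(z)$. The numbers $d_i-t_i$ are nonnegative and sum to $f(z)\le 11$, so (A2) holds. The identity for the potentials is immediate. ∎

Now let $L$ be a list assignment with $|L|\ge f$, let $X\subseteq V$, and let $\alpha$ be a color. Define $L'$ on $V-X$ by deleting $\alpha$ from the list of every vertex with a neighbor in $X$. An *obstruction for $(X,\alpha)$* is a minimal set $F\subseteq V-X$ such that $G[F]$ is not $L'$-colorable. An obstruction exists if $G$ is not $L$-colorable, $X$ is independent, and $\alpha$ lies in the list of every vertex of $X$.

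**Lemma 7 (precoloring).** *Let $F$ be an obstruction for $(X,\alpha)$, and let $U=V-X-F$. For $u\in F$ put*
$$h'(u)=h(u)-d_U(u)-\max(d_X(u)-1,\,0).$$
*Then $d_F(u)\ge|L'(u)|$ and $h'(u)\ge0$ for all $u\in F$, and $(G[F],h')$ is admissible.*

*Proof.* By Lemma 4, the function $d_F-|L'|$ is nonnegative and satisfies (A3) on $G[F]$. Since $|L'(u)|\ge f(u)-\min(d_X(u),1)$, this function is at most $h'$. Finally, $d_F-h'\le f\le11$. ∎

## 4. A minimal counterexample

Suppose Theorem 3 is false. Let $(G,h)$ be an admissible, non-exceptional pair with $Q(V)\le8$ and with as few vertices as possible. Then $|V|\ge2$, and the following holds.

**(M)** *Every admissible pair on fewer vertices has potential at least 4. Its potential is at least 7 unless it is an atom, and at least 9 unless it is exceptional.*

In particular, (M) applies to $(G[S],h)$ for each nonempty $S\subsetneq V$. We call $S$ exceptional if this pair is exceptional.

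Define the *cost* of a vertex by $\kappa(v)=d(v)-4-2h(v)$. Then
$$Q(V-v)=Q(V)+\kappa(v),\qquad \kappa(v)=f(v)-4-h(v)\le7-h(v).\tag{1}$$

**Claim 1.** *Every vertex $v$ satisfies $f(v)\ge5+h(v)$.*

*Proof.* Otherwise $\kappa(v)\le0$, so $B=V-v$ is exceptional. From $Q(V)\le8$ we get $d(v)\ge Q(B)-4+2h(v)$.

If $B$ is an atom, then $V$ is exceptional by Lemma 5(b) and (T).

If $B$ has type E2, then $d(v)\ge3+2h(v)$. By Lemma 5(b), $v$ is adjacent to all of $B$. So $V$ has type E1.

If $B$ has type E3, then $Q(B)\ge7+h(B)$, so $d(v)\ge3+h(B)+2h(v)$. But Lemma 5(b), applied to both parts, gives $d(v)\le2+h(B)+2h(v)$.

Each case is a contradiction. ∎

**Claim 2.** *For every vertex $x$, the graph $G-x$ is connected.*

*Proof.* Otherwise Lemma 6 gives two smaller admissible pairs, each with at least two vertices, whose potentials sum to at most 12. By (M), one of them, say the first, is a $K_8$, and the second is exceptional.

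If the second is also a $K_8$, then $d(x)=14$, so $h(x)\ge3$ by (A2). The potentials then sum to at least 14, which is impossible.

So the second has type E2 or E3, and the first has excess zero. Hence $h(x)\le1$ and $d(x)\le12$. Thus $x$ has at most five neighbors in the second pair, which must therefore have type E3 with $\{x\}$ as a part. But then $(G,h)$ has type E3, a contradiction. ∎

Since $V$ is not reducible, we can fix lists $L$ with $|L(v)|=f(v)$ for all $v$, such that $G$ is not $L$-colorable.

**Claim 3.** *If $x\in W\subsetneq V$ and $\alpha\in L(x)$, then $G[W]$ has an $L$-coloring in which $x$ has color $\alpha$.*

*Proof.* Otherwise $W-x$ contains an obstruction $F$ for $(\{x\},\alpha)$. Take $U$ and $h'$ from Lemma 7, and put $c=e(F,U)$. The set $U$ is nonempty, so $c\ge1$ by Claim 2.

Call $(G[F],h')$ and $(G[U],h)$ the two *sides*. The first has potential $q=Q(F)-2c$. Since $Q(V-x)=Q(F)+Q(U)-c$, equation (1) gives
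$$q+Q(U)+c\le8+\kappa(x).\tag{2}$$
As $\kappa(x)\le7$, at least one side is exceptional. Put $\eta=h'(F)+h(U)$, so that $h(V-x)=\eta+c$.

*Case 1: exactly one side is exceptional.* By (2), its potential is at most $\kappa(x)-1-c\le5$. So this side is an atom $A$ with excess zero, and $\kappa(x)\ge5+c$. It follows that
$$c+h(x)\le2,\qquad d(x)\ge9+c+2h(x).$$
The set $B=V-A$ satisfies $Q(B)\le8-Q(A)+c+d_A(x)$.

If $A=F$, then $h(A)=c$, and Lemma 5(b) gives $d_A(x)\le h(x)+c+1$. Hence $Q(B)\le5+h(x)\le6$, so $B$ is an atom. But $d_B(x)\ge8$, a contradiction.

If $A=U$, then $d_A(x)\le h(x)+1$. Hence $Q(B)\le5+c+h(x)\le7$ and $d_B(x)\ge9$. But exceptional pairs of potential at most 7 have maximum degree at most 8.

*Case 2: both sides are exceptional, and $x$ is not adjacent to all vertices of a side of type E2.* Let $r\in\{2,3,4\}$ be the total number of parts. The table gives $q+Q(U)\ge8+3(r-2)+\eta$. By Lemma 5(b), $d(x)\le r(h(x)+1)+\eta+c$. With (2), these give
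$$3(r-2)+\eta+c\ \le\ \kappa(x)\ \le\ (r-2)h(x)+r-4+\eta+c.$$
Thus $(r-2)h(x)\ge2r-2$. This excludes $r=2$. It forces $h(x)\ge4$ if $r=3$, and $h(x)\ge3$ if $r=4$. Both contradict $3(r-2)+1\le\kappa(x)\le7-h(x)$.

*Case 3: both sides are exceptional, and $x$ is adjacent to all vertices of a side $P$ of type E2.* Let $R$ be the other side, and let $q_R$ be its potential as a side. By (2),
$$q_R+c-1\ \le\ \kappa(x)=3+d_R(x)-2h(x)\ \le\ 7-h(x).\tag{3}$$
If $R$ is not an atom, then (3) forces $q_R=7$, $c=1$, $h(x)=0$ and $d_R(x)=4$. Then $\eta=0$, and Lemma 5(b) gives $d_R(x)\le2+c=3$, a contradiction.

So $V$ is the union of the atoms $P+x$ and $R$. There are $d_R(x)+c$ edges between them, and $h(V)=h(x)+\eta+c$. Since $V$ is not exceptional, (T) gives
$$d_R(x)\ge h(x)+\eta+2.\tag{4}$$
By Lemma 5(b) this is impossible if $R=U$. Hence $U=P$ is a $K_7$ of low vertices, and $F=R$ is a $K_8$. We now color $G$ directly.

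By (3), $2\eta+c+h(x)\le4$. In particular $\eta\le1$, $c\le4$, and $d_F(x)\le4+h(x)\le7-2\eta$. Together with (4), this shows that $F$ contains a neighbor $u$ and a non-neighbor $u'$ of $x$ with $h'(u)=h'(u')=0$.

Each $w\in F$ has $|L(w)|=7-h'(w)+d_{\{x\}}(w)$, so $|L(u)|=8$ and $|L(u')|=7$. Since $c\le4$, some $w_0\in U$ has no neighbor in $F$, and then $|L(w_0)|=7$. Finally, $|L(x)|\ge9$ by (4).

Give $u$ a color outside $L(u')$, and give $x$ a different color outside $L(w_0)$. Color the rest of $F$ greedily, starting with the vertex having $h'=1$ if there is one, and ending with $u'$. Then color $U$ greedily, ending with $w_0$. This is an $L$-coloring of $G$, a contradiction. ∎

**Claim 4.** *Let $v$ be low.*

(a) *Every neighbor $x$ of $v$ has $L(x)\subseteq L(v)$. In particular, adjacent low vertices have equal lists and equal degrees.*

(b) *The lists of any two neighbors of $v$ intersect.*

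(c) *The neighborhood of $v$ is not a clique.*

*Proof.* (a) Otherwise, by Claim 3, we can color $G-v$ so that $x$ has a color outside $L(v)$. This coloring extends to $v$.

(b) A low neighbor has list $L(v)$. A high neighbor has at least six colors by Claim 1, all of them in $L(v)$, and $|L(v)|\le11$.

(c) Otherwise, by (a), $v$ and its neighbors form a clique that is not $L$-colorable. By Claim 3 this clique is all of $G$. Its order $n$ is 6, 7 or 8, by Claim 1 and (A1). Now $Q(V)=n(9-n)/2+2h(V)\le8$ makes $V$ exceptional. ∎

## 5. Precoloring two neighbors of a low vertex

There is a low vertex, since otherwise $Q(V)\ge6|V|-e(V)\ge9$ by (A1). Let $\ell$ be the **minimum degree of a low vertex**, so $5\le\ell\le11$.

In the subgraph induced by the low vertices, take a component $T$ containing a vertex of degree $\ell$ in $G$. By Claim 4(a), all vertices of $T$ have degree $\ell$ in $G$. Since $V(T)$ is not reducible, the degree-choosability theorem shows that its blocks are cliques or odd cycles.

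Fix a vertex $v$ of $T$ that is not a cut vertex of $T$. Its low neighbors either form a clique or are exactly two in number. By Claim 4(c), $v$ has two nonadjacent neighbors $x,y$. Choose them not both low if possible, and label them so that $h(x)\le h(y)$. Put $H=h(x)+h(y)$. Then:

**(H)** *If $H=0$, then $x,y$ are the only low neighbors of $v$, and $\ell\le8$.*

Indeed, in that case $x,y$ is the only nonadjacent pair of neighbors of $v$. So $v$ and its neighbors other than $x$ form a clique of size $\ell$.

By Claim 4(a), every neighbor $w$ of $v$ has $\kappa(w)\le\ell-4-h(w)$. In particular,
$$\kappa_0:=\kappa(x)+\kappa(y)\le2\ell-8-H.\tag{5}$$

Choose $\alpha\in L(x)\cap L(y)$, and let $F$ be an obstruction for $(\{x,y\},\alpha)$. Take $U$ and $h'$ from Lemma 7. The vertex $v$ loses two neighbors but only one color, so $v\in U$ by that lemma.

Put $c=e(F,U)$, and let $m$ be the number of common neighbors of $x$ and $y$ in $F$. Then $h(F)=h'(F)+c+m$, so the pair $(G[F],h')$ has potential $q=Q(F)-2c-2m$. Since $Q(V-x-y)=Q(V)+\kappa_0$, we obtain
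$$q+Q(U)+c+2m\le8+\kappa_0.\tag{6}$$

**Claim 5.** *The pair $(G[F],h')$ is not exceptional. Hence $q\ge9$.*

*Proof.* Suppose it is exceptional. Every $u\in F$ has $d_F(u)\ge f(u)-1\ge4$, so no part is a single vertex.

*Case 1: $\ell\ge9$.* At least $|F|-2j$ vertices $u\in F$ have $d_F(u)\le7$. Each of them has $f(u)\le8<\ell$, and so is high. Therefore $c+m\ge|F|-2j-h'(F)$. Also $e(F,\{x,y\})\le|F|+m$. The set $V-F$ is not a clique, so $Q(V-F)\ge7$. Hence
$$Q(V)=Q(V-F)+q+c+2m-e(F,\{x,y\})\ \ge\ 7+q-h'(F)-2j.$$
By the table, the right side is at least 10, a contradiction.

*Case 2: $\ell\le8$ and $U=\{v\}$.* Here $Q(U)=4$ and $c=\ell-2\ge3$. By (5) and (6), $q\le\ell-2\le6$, so $F$ is a $K_8$. Then $d(x)+d(y)\le10+m$, which gives $\kappa_0\le2+m$. Now (6) yields $11+2m\le10+m$, a contradiction.

*Case 3: $\ell\le8$ and $|U|\ge2$.* Since $d_U(v)\le6$, the set $U$ is not an atom. So $Q(U)\ge7$, and (5) and (6) give
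$$q+c+2m+H\le9.\tag{7}$$
Let $K$ be a part of $F$. We claim that
$$H+h(K)\ge|K|-2-j.\tag{8}$$

Let $K_0$ be the set of low vertices of $K$ with no neighbor in $F-K$. Then $|K_0|\ge|K|-j-h(K)$. Because $h'\ge0$, a vertex of $K_0$ has no neighbor in $U$ and at most one in $\{x,y\}$. By Claim 4(c), it has exactly one neighbor in $\{x,y\}$, and that neighbor is not adjacent to all of $K$. There are three possibilities.

- If $K_0$ is empty, (8) is immediate.
- If both $x$ and $y$ have neighbors in $K_0$, then each also has a non-neighbor in $K_0$. By Lemma 5(a), $|K_0|\le(h(x)+1)+(h(y)+1)$, which gives (8).
- Suppose that only one of them, call it $w$, has neighbors in $K_0$. Take a non-neighbor $u\in K-K_0$ of $w$. Counting in $K-u$ and using Lemma 5(a), we get
$$|K|-1-j-(h(K)-h(u))\ \le\ |K_0|\ \le\ h(w)+h(u)+1,$$
which again gives (8).

Now use (8) together with $h(K)\le h'(K)+c+m$.

- For type E1, $H+h'(F)+c+m\ge6$ and $q=4+2h'(F)$.
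- For type E2, $H+c+m\ge5$ and $q=7$.
- For type E3, choose $K$ with $h'(K)=0$. Then $H+c+m\ge4$ and $q\ge7$.

Each case contradicts (7). ∎

From (6) and Claim 5,
$$Q(U)+c\le\kappa_0-1.\tag{9}$$

The next claim shows that $U$ is not exceptional. Its second half is needed in Section 6.

**Claim 6.** *Let $X$ be a set of neighbors of $v$ containing $x$ and $y$. For $Y\subseteq V-X$, put $g(Y)=Q(Y)+e(Y,V-X-Y)$. Suppose $Y$ is exceptional and $v\in Y$.*

(a) *If $|X|=2$, then $g(Y)\ge2\ell-8-H$.*

(b) *If $|X|=3$, $\ell\ge10$ and $Y\ne\{v\}$, then $g(Y)\ge3\ell-16-h(X)$.*

*Proof.* Every part $A$ of $Y$ satisfies $g(Y)\ge g(A)$. Indeed, adding a second part increases the potential by at least $4-j$ and decreases the edge term by at most $j$, and $j\le2$.

Put $s=|X|$, and recall that low vertices have degree at least $\ell$. If the part $A$ is a $K_7$, then all its vertices are low, so
$$g(A)\ge7+7(\ell-6-s).\tag{10}$$
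If $A$ is a $K_8$ with $t=h(A)\le2$, then it has at least $8-t$ low vertices. For $\ell\ge7$, Lemma 5(b) therefore gives
$$g(A)\ge4+2t+(8-t)(\ell-7)-h(X)-s(t+1).\tag{11}$$

(a) Let $A$ be the part containing $v$.

- If $A=\{v\}$, then $g(A)=\ell+2$. This suffices because $\ell\le10+H$ by (H).
- If $A$ is a $K_7$, then $\ell\ge8$, and $H\ge1$ by (H). By (10), $g(A)\ge7\ell-49\ge2\ell-9$.
- If $A$ is a $K_8$, then $\ell\ge9$. By (11), $g(A)\ge6\ell-40-H\ge2\ell-8-H$.

(b) If $Y$ has a part $K_8$, then (11) gives $g(Y)\ge6\ell-43-h(X)$. If $Y$ is a $K_7$, then (10) gives $g(Y)\ge7\ell-56$. Otherwise $Y$ consists of two low vertices, and $g(Y)\ge7+2(\ell-4)$. Each bound suffices for $\ell\in\{10,11\}$. ∎

If $U$ were exceptional, Claim 6(a) and (5) would give $Q(U)+c\ge\kappa_0$, contrary to (9). Hence $Q(U)\ge9$, and (9) gives $\kappa_0\ge10+c$. By (5), $\ell\ge9$, and so $H\ge1$ by (H). Using (5) and (9) again, we conclude that
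$$\ell\in\{10,11\},\qquad \kappa_0\le2\ell-9\le13,\qquad c\le3,\qquad Q(U)\le12.\tag{12}$$

## 6. Precoloring a third neighbor

From now on, every low vertex has degree at least 10.

**Claim 7.** *Let $w\in Y\subseteq V$ with $|Y|\ge2$. Suppose at most three edges join $Y-w$ to $V-(Y\cup\{x,y\})$. If an excess function $h^*$ agrees with $h$ on $Y-w$, then $(G[Y],h^*)$ is not exceptional.*

*Proof.* Suppose it is exceptional. If $|Y|=2$, the vertex other than $w$ is low and has degree at most $1+2+3=6$ in $G$, which is impossible.

So there is a part of size 7 or 8. Discard from it $w$, the vertices with $h^*>0$, and the ends of the $j$ edges between the parts. By the table, at least four vertices remain. They are low and have at most seven neighbors in $Y$. One of them has no neighbor outside $Y\cup\{x,y\}$. Its degree is then at most 9, a contradiction. ∎

**Claim 8.** *Some $z\in U$ is adjacent to $v$, is not adjacent to $x$, and has no neighbor in $F$.*

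*Proof.* By Claim 7 with $w=x$, we have $Q(U+x)\ge9$. Therefore
$$8+\kappa(y)\ \ge\ Q(V-y)=Q(F)+Q(U+x)-c-d_F(x)\ \ge\ 18+c-d_F(x).$$
Since $\kappa(y)\le7-h(y)\le7-h(x)$, we get $d_F(x)\ge3+c+h(x)$. As $d(x)\le\ell+h(x)$, the vertex $x$ has at most $\ell-4-c$ neighbors in $U-v$.

The vertex $v$ has $\ell-2$ neighbors besides $x$ and $y$. At most $c$ of them lie in $F$ or have a neighbor in $F$, because each such vertex accounts for a different edge between $F$ and $U$. So at least two neighbors of $v$ have the required properties. ∎

Fix such a vertex $z$. Its only possible neighbor outside $U$ is $y$.

By Claim 4(b), there is a color $\beta\in L(x)\cap L(z)$. By Claim 3, $G[F\cup\{x,y\}]$ has an $L$-coloring $\varphi$ with $\varphi(x)=\beta$. For $u\in U$, let $L_1(u)$ consist of the colors of $L(u)$ that $\varphi$ does not use on neighbors of $u$. Then $|L_1|\ge f_U$, and $G[U]$ is not $L_1$-colorable.

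Choose a color $\gamma$ as follows.

- If $\varphi(y)\ne\beta$, put $\gamma=\beta$.
- If $\varphi(y)=\beta$, then $|L_1(v)|\ge f_U(v)+1$. Take any $\gamma\in L_1(z)$, and delete it from $L_1(v)$ if it is there.

In both cases we still have $|L_1|\ge f_U$, and $G[U]$ is still not $L_1$-colorable. Moreover $\gamma\in L_1(z)\setminus L_1(v)$, and the set $\{\varphi(x),\varphi(y),\gamma\}$ has at most two elements.

Apply Lemma 7 to the pair $(G[U],h)$ with lists $L_1$. Let $F_2$ be an obstruction for $(\{z\},\gamma)$, and put
$$U_2=U-z-F_2,\qquad c_2=e(F_2,U_2).$$
We have $v\in U_2$, since $v$ loses a neighbor but no color. Lemma 7 gives an admissible pair $(G[F_2],h'')$ with $h(F_2)=h''(F_2)+c_2$, whose potential is $q_2=Q(F_2)-2c_2$.

A vertex $u\in F_2$ has lost at most $2+d_F(u)$ colors from $L(u)$ in total. So Lemma 7 also gives
$$f(u)\le d_{F_2}(u)+2+d_F(u)\qquad(u\in F_2).\tag{13}$$

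Put $\lambda=d_U(z)-4-2h(z)$. Then $\lambda\le\kappa(z)\le7-h(z)$ and $Q(U)=q_2+Q(U_2)+c_2-\lambda$. By (9) and (12),
$$q_2+Q(U_2)+c+c_2\ \le\ \kappa_0+\lambda-1\ \le\ 19.\tag{14}$$

We derive a contradiction in each of four exhaustive cases.

**Case 1: $U_2$ is exceptional and $U_2\ne\{v\}$.** Apply Claim 6(b) with $X=\{x,y,z\}$. It gives
$$Q(U_2)+c+c_2\ \ge\ 3\ell-16-h(X)\ \ge\ \kappa_0+\kappa(z)-4.$$
Since $q_2\ge4$, this contradicts (14).

**Case 2: $U_2=\{v\}$.** Here $c+c_2\ge\ell-3$. By (12) and (14),
$$q_2\le\lambda+\ell-11\le\lambda\le7.$$
In particular, $(G[F_2],h'')$ is exceptional.

If $F_2$ is a clique, then $z$ has at most seven neighbors in it by (A1). So $d_U(z)\le8$ and $d(z)\le9$, which means that $z$ is high. Then $\lambda\le2<q_2$, a contradiction.

Otherwise $q_2=\lambda=7$, so $d_U(z)\ge11$ and $|F_2|\ge10$. Thus $F_2$ consists of two copies of $K_8$ joined by one edge, and $h''=0$. Fourteen of its vertices have $d_{F_2}=7$. By (13), each of these is high or has a neighbor in $F$. Since $h(F_2)=c_2$, we get $c+c_2\ge14$, contradicting (14).

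**Case 3: $U_2$ is not exceptional, but $(G[F_2],h'')$ is.** By (14), $q_2+c+c_2\le10$.

Suppose first that $|F_2|\le2$. By (13) and $c\le3$, each $u\in F_2$ has $f(u)\le6$ and is therefore high. Claim 1 then gives $f(u)\ge6$, so $d_{F_2}(u)=1$ and $d_F(u)=3$. Hence $F_2$ has two vertices, each with three neighbors in $F$. This contradicts $c\le3$.

So $F_2$ has a part $K$ of size 7 or 8. By (13), every vertex of $K$ is high, has a neighbor in $F$, or has a neighbor in $F_2-K$. Hence $|K|\le h''(F_2)+c_2+c+j$. By the table,
$$q_2+c+c_2\ \ge\ |K|+q_2-h''(F_2)-j\ \ge\ 12,$$
a contradiction.

**Case 4: neither $U_2$ nor $(G[F_2],h'')$ is exceptional.** Now (12) and (14) give
$$c+c_2\le\lambda-6\le1-h(z).$$
By Claim 7 with $w=z$, neither $F_2+z$ nor $U_2+z$ is exceptional, whatever excess is assigned to $z$.

If $c_2=0$, apply Lemma 6 to $(G[U],h)$ at $z$. This is allowed because $d_U(z)\ge d(z)-1\ge h(z)$. Both resulting pairs have potential at least 9, so $Q(U)\ge14$.

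If $c_2=1$, then $z$ is low, and
$$Q(U)=Q(F_2+z)+Q(U_2+z)-4-1\ge13.$$

Both conclusions contradict the bound $Q(U)\le12$ in (12).

So no counterexample exists. This proves Theorem 3, and with it Theorems 2 and 1. ∎

## References

1. *Open problems for the Barbados Graph Theory Workshop 2018*. https://web.math.princeton.edu/~pds/barbados18/openproblems2018.pdf
2. J. Battle, F. Harary and Y. Kodama, Every planar graph with nine points has a nonplanar complement, *Bull. Amer. Math. Soc.* 68 (1962), 569–571.
3. O. V. Borodin, *Problems of colouring and of covering the vertex set of a graph by induced subgraphs* (in Russian), Ph.D. thesis, Novosibirsk, 1979.
4. P. Bradshaw, Density of list- and correspondence-critical graphs, arXiv:2608.06757 (2026).
5. P. Bradshaw, I. Choi, A. Kostochka and J. Xu, A lower bound on the number of edges in DP-critical graphs, preprint (2024).
6. P. Erdős, A. L. Rubin and H. Taylor, Choosability in graphs, *Congr. Numer.* 26 (1980), 125–157.
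7. M. Gardner, Mathematical Games, *Scientific American* 242(2) (1980), 14–21.
8. E. Gethner, To the Moon and beyond, in *Graph Theory: Favorite Conjectures and Open Problems – 2*, Springer, 2018, 115–133.
9. T. Kelly and L. Postle, On the density of critical graphs with no large cliques, arXiv:1911.02661.
10. A. Kostochka and M. Yancey, Ore's conjecture on color-critical graphs is almost true, *J. Combin. Theory Ser. B* 109 (2014), 73–101.
11. L. Lovász, Three short proofs in graph theory, *J. Combin. Theory Ser. B* 19 (1975), 269–271.
12. G. Ringel, *Färbungsprobleme auf Flächen und Graphen*, VEB Deutscher Verlag der Wissenschaften, Berlin, 1959.
13. S. Szeider, Biplanar graphs with independence number two are 9-colorable, arXiv:2609.28102 (2026).
14. W. T. Tutte, The non-biplanar character of the complete 9-graph, *Canad. Math. Bull.* 6 (1963), 319–330.
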